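\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\MPC}{\textsf{MPC}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\IS}{\mathcal{I}}
\newcommand{\key}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}

\title{\textbf{A Conditional Polylogarithmic Lower Bound for Maximal Independent Set
in Massively Parallel Computation with Low Space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

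\begin{document}
\maketitle

\begin{abstract}
In the Massively Parallel Computation (\MPC) model with $n^{\eps}$ space per machine, a
\emph{maximal independent set} (MIS) can be found in $\widetilde O(\sqrt{\log n})$ rounds,
while conditional lower bounds stop at $\Omega(\log\log n)$. Whether $\poly(\log\log n)$
rounds suffice is a central open question about the model.

We give a conditional negative answer. Assuming subexponentially secure pseudorandom
functions in $\NC^1$, we show that an $R$-round MIS algorithm lets \MPC{} perform
$\Theta(\log^{1/4}n/\log\log n)$ consecutive \emph{adaptive} memory accesses in $O(R)$ rounds.
A $\poly(\log\log n)$-round algorithm would therefore speed up \emph{every} sequential
word-RAM program by a factor of $\log^{1/4-o(1)}n$. Under the conjecture that adaptive
accesses cannot be sped up, MIS has no algorithm with $o(\log^{1/4}n/\log\log n)$ rounds. We
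support the conjecture by proving its analogue relative to a random oracle.

The bound holds for every constant $\eps<1$, for randomized and component-unstable
algorithms, and for any polynomial total space, provided that local computation takes
polynomial time. Its main ingredient is a family of graphs in which every MIS decodes most of
a nested secret sharing, and in which an adaptive computation can be planted without being run.
\end{abstract}

\section{Introduction}

The \MPC{} model \cite{KSV10} describes what systems such as MapReduce can compute with few
rounds of communication. Much of its appeal comes from problems whose logarithmic parallel
running time drops to $\poly(\log\log n)$ rounds. Maximal independent set is one of them when
the space of a machine is about the number $n$ of nodes \cite{GGKMR18}. No such algorithm is
known for machines with polynomially less space. Ghaffari and Grunau \cite{GG25} describe
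improving the current bound, for example to $\poly(\log\log n)$, as one of the central open
problems in the area.

This paper shows that, under two assumptions stated below, \emph{the low-space complexity of
MIS is $\log^{\Theta(1)}n$}. The reason is that MIS can carry out an arbitrary short sequential
computation in which each memory access depends on the previous ones.

\paragraph{The \MPC{} model.}
The input is spread over machines that have $S$ words of local space each. In a round, every
machine computes on its own data and then sends and receives at most $S$ words. We consider
$S=O(n^{\eps})$ for a constant $0<\eps<1$. An algorithm is \emph{efficient} if its total space
and its local computation time are polynomial in the input size. Algorithms may be randomized,
and unless we say otherwise they must succeed with probability at least $2/3$.

\paragraph{Known bounds.}
Luby's algorithm \cite{Luby86} finds an MIS in $O(\log n)$ rounds, and Ghaffari and Uitto
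\cite{GU19} improved this to $\widetilde O(\sqrt{\log n})$. Czumaj, Davies, and Parter
\cite{CDP20} gave a deterministic algorithm with $O(\log\Delta+\log\log n)$ rounds for graphs of
maximum degree $\Delta$. The $\sqrt{\log n}$ barrier has been broken for edge orientation and
related peeling problems \cite{GG25,MPS26}, which suggested that MIS might follow.

Lower bounds have to be conditional, because a superconstant bound against polynomially many
machines would separate $\NC^1$ from $\mathsf P$ \cite{RVW18}. Assuming that distinguishing one
cycle from two takes $\Omega(\log n)$ rounds, Ghaffari, Kuhn, and Uitto \cite{GKU19} proved that
component-stable algorithms need $\Omega(\log\log n)$ rounds for MIS (see also \cite{CDP21}).
Their method turns a bound of $r$ rounds in the \LOCAL{} model into $\Omega(\log r)$ \MPC{}
rounds. It cannot go further for MIS, where $r=O(\log n)$, even with the nearly tight \LOCAL{}
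bound of Khoury and Schild \cite{KS26}. We know of no earlier $\omega(\log\log n)$ bound for MIS
under any assumption.

\subsection{New results}

We reduce from the following generic task. Let $N=2^{\ell}$, and let
$\tau:\{0,1\}^{\ell}\to\{0,1\}$ be a table that is spread over the machines. A \emph{probe
program} of length $t$ consists of an initial \emph{state}, which is a bit string, and $t$ Boolean
circuits of fan-in two, depth at most $\ell^{1/4}$, and size at most $2^{\sqrt\ell}$. In step
$j$, the $j$th circuit maps the current state to a string and a list of addresses. The new state
is that string followed by the bits of $\tau$ at those addresses. To \emph{evaluate} the program
is to compute its final state.

Evaluation step by step takes $O(t)$ rounds. If the state has only $O(\log N)$ bits, one can
enumerate all states and finish in $O(\log t)$ rounds by pointer doubling. Our first assumption
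says that no shortcut exists for longer states.

\begin{conjecture}[Adaptive probes are sequential]\label{conj:probe}
For every constant $\eps<1$, no efficient \MPC{} algorithm with local space $O(N^{\eps})$
evaluates all probe programs of length $\log N$ in $o(\log N)$ rounds.
\end{conjecture}

The conjecture is in the spirit of the random-oracle lower bound of Chung, Ho, and Sun
\cite{CHS20}. Their bound loses polylogarithmic factors, which matter here, so we prove a
version without this loss in Section~\ref{sec:oracle}. We do not know how to derive
Conjecture~\ref{conj:probe} from the conjecture on one versus two cycles. Our second assumption
is standard in cryptography.

\begin{assumption}\label{ass:prf}
Subexponentially secure pseudorandom functions exist in $\NC^1$ (see Section~\ref{sec:prf}).
\end{assumption}

\begin{theorem}[Lower bound for MIS]\label{thm:main}
Suppose that Conjecture~\ref{conj:probe} and Assumption~\ref{ass:prf} hold. Then for every
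constant $\eps<1$, no efficient \MPC{} algorithm with local space $O(n^{\eps})$ finds an MIS in
\[
  o\!\left(\frac{\log^{1/4}n}{\log\log n}\right)
\]
rounds, even on graphs of maximum degree $n^{o(1)}$.
\end{theorem}

In particular, the term $\log\Delta$ in the bound of \cite{CDP20} cannot be replaced by
$\poly(\log\log\Delta)$, with or without randomization. Theorem~\ref{thm:main} follows from a
reduction that does not use the conjecture. Throughout the paper, logarithms are binary and
\[
  d=\left\lfloor \log^{1/4}N/\log\log N\right\rfloor .
\]

\begin{theorem}[MIS performs adaptive probes]\label{thm:red}
Suppose that Assumption~\ref{ass:prf} holds, and let $0<\eps<\eps'<1$. Suppose that an efficient
algorithm with local space $O(n^{\eps})$ finds an MIS in $R(n)\ge1$ rounds. Then an efficient
algorithm with local space $O(N^{\eps'})$ evaluates every probe program of length $t\le\poly(N)$,
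with high probability, in $O(\lceil t/d\rceil\cdot R(n))$ rounds, where $n=N^{1+o(1)}$. It runs
the MIS algorithm only on graphs of maximum degree $n^{o(1)}$.
\end{theorem}

A much weaker conjecture thus rules out $\poly(\log\log n)$ rounds. If programs of length
$\log N$ need $\log^{3/4+c}N$ rounds for some $c>0$, then MIS needs $\log^{c-o(1)}n$ rounds.

\subsubsection{Our approach: planting a computation in a graph}

An MIS algorithm has a great deal of freedom, since every independent set extends to a maximal
one. If it can recognize the part of the graph that holds our computation, it can fill in that
part arbitrarily. So we need a graph in which \emph{most} parts of every MIS are forced, and we
need to hide which part we care about.

\paragraph{Forcing.}
The graph consists of cliques, which we call \emph{cells}. A cell has a sequence of true labels,
and its nodes are all possible guesses of these labels. Only the last label is given. Cells are
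arranged in groups in which any two members can decode their previous label from their current
ones. We join two nodes if this decoding shows that \emph{both} guess wrongly. So an independent
set has at most one such wrong guess per group. The group sizes grow geometrically along the
sequence, which ensures that the few wrong guesses dominate few correct ones.

\paragraph{Hiding and evaluating.}
We make the first label of a secret \emph{root} cell equal to the masked output of the program.
We cannot compute this label, but we can write a formula for it. Each step then expresses the
labels of the cells through labels with simpler formulas, until the last labels can be computed
directly. Masks make the whole structure indistinguishable from one in which the root is not
special.

\paragraph{Probes.}
A cell that guessed a whole address would need $N$ nodes, and we could afford this only a
constant number of times. Instead, we cut the address into $m$ blocks and apply them in $m$
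consecutive steps. A single guess of $\ell/m$ bits per cell serves all these steps. A program of
length $d$ then needs $T=O(dm)$ steps, and each step adds $\widetilde O(T)$ to the logarithm of
the size of the graph. The total overhead $\widetilde O(d^2m^2)+O(d\ell/m)$ is $o(\ell)$ when
$d$ is slightly less than $m\approx\ell^{1/4}$.

\subsubsection{Implications for sequential computation}

Theorem~\ref{thm:red} turns a fast MIS algorithm into a speed-up of arbitrary sequential
programs. We consider word RAMs with $O(\log N)$-bit words whose operations have circuits of
depth $O(\log\log N)$, as addition, multiplication, comparisons, and shifts do. In \emph{tree
evaluation} \cite{CMWBS12}, the leaves of a complete binary tree hold values, every inner node
holds the table of a function of its two children, and the task is to find the value of the root.

\begin{corollary}\label{cor:ram}
Under the hypotheses of Theorem~\ref{thm:red}, each of the following can be done with high
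probability in $O(\lceil t/d\rceil\cdot R(N^{1+o(1)}))$ rounds with local space $O(N^{\eps'})$:
\begin{enumerate}
\item[(i)] simulating $t\le\poly(N)$ steps of any word-RAM program with $N$ bits of memory;
\item[(ii)] solving an $N$-bit instance of tree evaluation of height $t$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let the table be the memory and simulate $d$ instructions at a time. The state holds the
registers and the list of writes made during these instructions. One instruction, including the
search of this list, takes $O(1)$ steps of a probe program. The list is then written to the
table. For (ii), store the instance in the table. A subtree of height $d$ is evaluated by a probe
program of length $O(d)$. Evaluate all lowest subtrees of this height in parallel, and repeat.
\end{proof}

So either of these problems can replace probe programs in Conjecture~\ref{conj:probe}.

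\paragraph{Comparison with earlier techniques.}
Assadi, Konrad, Naidu, and Sundaresan \cite{AKNS24} constrain an MIS by completely joining the
unwanted nodes of two copies of a graph, in a lower bound for streaming. Our edges do the same,
except that the reduction does not know which nodes are unwanted. Geometrically growing degrees
go back to Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}, and cliques act as variables also in
\cite{KS26}. Our masking uses Shamir's secret sharing \cite{Sha79} and the randomized encoding of
a product \cite{Bea91,IK00}, with pseudorandom masks as in garbled circuits \cite{Yao86}.
Lemma~\ref{lem:spread} is the random self-reduction of polynomials \cite{BF90}, in the form that
Cook and Mertz \cite{CM24} used for tree evaluation. Lower bounds without component stability
have been proved for other problems, such as metric spanning trees \cite{ABJLMZ24}.

\section{Preliminaries}

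We write $[k]=\{1,\dots,k\}$ and assume that $N$ is sufficiently large. All fields have
characteristic two, so addition and subtraction coincide.

\subsection{Communication in low-space \MPC}

\begin{lemma}[\cite{GSZ11}]\label{lem:comm}
For every constant $\eps>0$, polynomially many items can be sorted, and their prefix sums
computed, in $O(1)$ rounds with local space $O(N^{\eps})$.
\end{lemma}

As usual, this lets us broadcast $N^{o(1)}$ words in $O(1)$ rounds. It also lets every machine
fetch a batch of entries from a distributed table in $O(1)$ rounds, if it knows their addresses.

\subsection{Pseudorandom functions}\label{sec:prf}

The precise meaning of Assumption~\ref{ass:prf} is as follows. There are a constant $0<c\le1$
and, for every $\kappa$, a family of functions $F_{\key}:\{0,1\}^{\kappa}\to\{0,1\}$ with these
properties. A key $\key$ can be sampled in time $\poly(\kappa)$. The map
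$(\key,y)\mapsto F_{\key}(y)$ has a Boolean formula of depth $O(\log\kappa)$ that can be
constructed in time $\poly(\kappa)$. No oracle circuit of size $2^{\kappa^c}$ distinguishes
$F_{\key}$, for a random key, from a uniformly random function with advantage more than
$2^{-\kappa^c}$. The construction of Naor and Reingold \cite{NR04} gives such a family under the
subexponential decisional Diffie--Hellman assumption.

We take $\kappa=\lceil\ell^{2/c}\rceil$. Then the formula has depth $O(\log\ell)$, and circuits of
size $\poly(N)$ have advantage $N^{-\omega(1)}$.

\subsection{Spreading a probe over the table}

The next lemma replaces one probe by a sum of probes to \emph{shifted} tables.

\begin{lemma}\label{lem:spread}
There are $\ell_0=\ell+O(\ell/\log\ell)$, a set $\Omega$ of size $2^{O(\log^2\ell)}$, and
$\F_2$-linear maps $M_\omega:\{0,1\}^{\ell}\to\{0,1\}^{\ell_0}$ for $\omega\in\Omega$, with the
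following property. From $\tau$ one can compute, in $O(1)$ rounds, tables
$\beta_\omega:\{0,1\}^{\ell_0}\to\F_2$ such that
\[
  \tau(z)=\sum_{\omega\in\Omega}\beta_\omega(x+M_\omega z)
  \qquad\text{for all }z\in\{0,1\}^{\ell}\text{ and all }x\in\{0,1\}^{\ell_0}.
\]
\end{lemma}

\begin{proof}
Let $s=\lceil\log^2\ell\rceil$ and $v=\lceil\ell/s\rceil$. Let $\GG$ be the field with
$2^{s+\lceil\log\ell\rceil+1}$ elements, and identify $\GG^v$ additively with
$\{0,1\}^{\ell_0}$. Fix an $\F_2$-subspace $H\subseteq\GG$ of size $2^s$ and an $\F_2$-linear
injection $\iota:\{0,1\}^{\ell}\to H^v$. Let $P$ be the polynomial of degree less than $|H|$ in
each of its $v$ variables that satisfies $P(\iota z)=\tau(z)$ and vanishes on the rest of $H^v$.
Its total degree is less than $v2^s<|\GG|-1$.

We have $\sum_{\omega\in\GG}\omega^e=0$ for $0\le e<|\GG|-1$. Hence
$\sum_{\omega\in\GG}P(\iota z+\omega x)=0$, that is,
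$\tau(z)=\sum_{\omega\ne0}P(\iota z+\omega x)$. Fix an $\F_2$-linear map $\phi:\GG\to\F_2$ with
$\phi(1)=1$. The identity in the lemma holds with $\Omega=\GG\setminus\{0\}$,
$\beta_\omega(y)=\phi(P(\omega y))$, and $M_\omega z=\omega^{-1}\iota z$.

The values of $P$ are obtained by univariate interpolation along each of the $v$ axes. A slice
along $\lfloor\eps v/2\rfloor$ axes has at most $N^{\eps/2+o(1)}$ entries and fits on one machine.
So $O(1/\eps)$ applications of Lemma~\ref{lem:comm} suffice.
\end{proof}

\subsection{Parameters}

For a sufficiently large constant $C$, let
\[
  m=\lceil\ell^{1/4}\rceil,\qquad h=Cm,\qquad T=d(h+m),\qquad
  B=2^{\lceil4\log\ell\rceil},\qquad K_r=B^r .
\]
Let $\F$ be the field with $2^b=2K_{2T}$ elements, and fix distinct nonzero elements
$\lambda_1,\dots,\lambda_{K_{2T}}\in\F$. Let
\[
  \rho=\lceil\ell_0/(mb)\rceil,\qquad A=\F^{\rho},\qquad X=A^m .
\]
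A basis of $\F$ over $\F_2$ identifies $X$ with the strings of $m\rho b\ge\ell_0$ bits. We view
$\beta_\omega$ as a table on $X$ that ignores the extra bits, and we pad $M_\omega z$ with zeros.
We have $T=O(\sqrt\ell/\log\ell)$, $b=O(\sqrt\ell)$, and $\rho b=O(\ell^{3/4})$. Therefore
\begin{equation}\label{eq:size}
  (T+d\rho)\,b=O(\ell/\log\ell),\qquad |A|=N^{o(1)},\qquad |X|=N^{1+o(1)} .
\end{equation}

\paragraph{Roadmap.}
Section~\ref{sec:graph} defines the graphs and shows that every MIS in them is almost entirely
forced. Section~\ref{sec:plant} plants a probe program in such a graph and proves
Theorems~\ref{thm:main} and~\ref{thm:red}. Section~\ref{sec:oracle} gives the random-oracle
evidence for Conjecture~\ref{conj:probe}.

\section{Graphs in which every MIS recovers hidden labels}\label{sec:graph}

In this section we define a distribution $\D_T$ of \emph{labeled systems}, and a graph
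$G(\Sigma)$ for every system $\Sigma$ in its support. The graph is partitioned into cliques, one
for each \emph{cell} of the system, and each clique contains one \emph{true} node.

\begin{theorem}\label{thm:force}
The graph $G(\Sigma)$ has $n=N^{1+o(1)}$ nodes and maximum degree $N^{o(1)}$, and it depends only
on the last label of each cell. Every MIS of $G(\Sigma)$ contains the true nodes of all but a
$4/\ell$ fraction of the cells.
\end{theorem}

\subsection{Labeled systems}\label{sec:systems}

A system is built in $T$ steps, divided into $d$ \emph{phases}. A phase consists of $h$
\emph{plain} steps followed by $m$ \emph{shift} steps. If $t$ is the $k$th shift step of its
phase, let $E_t:A\to X$ place its argument in the $k$th block and zeros in the other blocks. If
$t$ is plain, let $E_t=0$. Let $\rho_t=\rho+4$ if $t$ is the last step of a phase, and $\rho_t=4$
otherwise. Let $Q_0$ be a set with one element, and let
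\[
  Q_t=Q_{t-1}\times[K_{2t-1}]\times[K_{2t}]^{\rho_t}.
\]
We call the second factor the \emph{split coordinate} of step $t$, and the last $\rho_t$ factors
its \emph{merge coordinates}. The elements of $Q_t$ are \emph{copies}, and the pairs
$(q,x)\in Q_t\times X$ are \emph{cells}.

A system at time $t$ gives every cell labels $\delta_0,\gamma_1,\delta_1,\dots,\gamma_t,\delta_t$,
with $\delta_s\in\F$ and $\gamma_s\in\F^{\rho_s}$. During the shift steps of a phase, every copy
$q$ also has an \emph{offset} $\alpha(q)\in A$, which does not depend on $x$. In plain steps we
read $E_t\alpha$ as zero.

In $\D_0$ the labels $\delta_0$ are independent and uniform. Step $t$ obtains $\D_t$ from
$\D_{t-1}$ as follows.
\begin{enumerate}
\item \emph{Union.} Place an independent sample of $\D_{t-1}$ in each \emph{slot}
$i\in[K_{2t-1}]$. Copy $u$ of the sample in slot $i$ is called $(u,i)$.

\item \emph{Split.} For $u\in Q_{t-1}$ and $y\in X$, the \emph{group} $(u,y)$ consists of the cells
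$((u,i),x)$ with $x+E_t\alpha(u,i)=y$. It has one cell in each slot. For each group choose two
uniform affine functions $f_1,f_2:\F\to\F$, and for each cell choose a uniform $a\in\F$, all
independently. The member of the group in slot $i$ gets the label $\gamma_t=(a,g,p_1,p_2)$, where
$p_1=f_1(\lambda_i)$, $p_2=f_2(\lambda_i)$, and $g$ is determined by
\begin{equation}\label{eq:split}
  \delta_{t-1}=a\,f_1(0)+f_2(0)+g .
\end{equation}
If $t$ is the last step of a phase, append the $\rho$ coordinates of $\alpha(u,i)$ to $\gamma_t$.

\item \emph{Merge.} Replace each copy $(u,i)$ by duplicates $(u,i,w)$, one for each
$w\in[K_{2t}]^{\rho_t}$, with the same labels and the same offset. Give their cells the new label
\begin{equation}\label{eq:merge}
  \delta_t=\sum_{e=1}^{\rho_t}\lambda_{w_e}\,\gamma_t[e].
\end{equation}

\item If $t$ is the last plain step of a phase, give every copy an independent uniform offset.
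\end{enumerate}

We will need the fact that only differences of offsets matter until the end of a phase.

\begin{lemma}\label{lem:offset}
Let $t_0$ be the last plain step of a phase, let $t_0\le t<t_0+m$, and fix a function
$\zeta:Q_{t_0}\to A$. Take a sample of $\D_t$ and, for every $u\in Q_{t_0}$, add $\zeta(u)$ to the
offset of each copy with prefix $u$. The result has distribution $\D_t$.
\end{lemma}

\begin{proof}
At time $t_0$ the offsets are uniform and independent of the labels. Each later step before the
end of the phase uses the offsets only to form groups. All cells of a group have the same prefix
$u$, so the addition does not change the partition into groups. The lemma follows by induction
on $t$.
\end{proof}

\subsection{The graph}\label{sec:def-graph}

Fix a system $\Sigma$ at time $T$. Write its labels in order as $L_0,\dots,L_{2T}$, so that
$L_{2t}=\delta_t$ and $L_{2t-1}=\gamma_t$. A \emph{node} of $G(\Sigma)$ consists of a cell and
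arbitrary guesses $\hat L_0,\dots,\hat L_{2T-1}$ for its labels. By convention $\hat L_{2T}$ is the
actual last label of the cell. The node is \emph{true} if all its guesses are correct.

The offset of a phase is part of $\gamma_{t'}$ for the last step $t'$ of that phase. So each node
guesses one offset per phase. When we discuss step $t$, we write $\hat\alpha$ for the guess that
belongs to the phase of $t$.

The nodes of each cell form a clique. The other edges come from \emph{checks} $1,\dots,2T$.
\begin{itemize}
\item \emph{Check $2t-1$.} Consider nodes in cells $(q,x)$ and $(q',x')$, where $q$ and $q'$ differ
only in the split coordinate of step $t$, with values $i\ne i'$. For $e=1,2$, let $\hat f_e$ be the
affine function through $(\lambda_i,\hat p_e)$ and $(\lambda_{i'},\hat p'_e)$. Join the nodes if
$x+E_t\hat\alpha=x'+E_t\hat\alpha'$ and \emph{both} nodes violate the equation
$\hat\delta_{t-1}=\hat a\hat f_1(0)+\hat f_2(0)+\hat g$.

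\item \emph{Check $2t$.} Consider nodes in cells $(q,x)$ and $(q',x)$, where $q$ and $q'$ differ
only in the $e$th merge coordinate of step $t$, with values $w\ne w'$. Join the nodes if, for
\emph{both} nodes, $\hat\gamma_t[e]$ differs from
$(\hat\delta_t+\hat\delta'_t)/(\lambda_w+\lambda_{w'})$.
\end{itemize}

Later steps only take unions of systems and duplicate them. So the groups of step $t$ reappear in
$\Sigma$, once for each value of the later coordinates. We call these the \emph{groups of check
$2t-1$}, and say that they \emph{test} $\delta_{t-1}$. A \emph{group of check $2t$} is a maximal set
of cells that differ only in one merge coordinate $e$ of step $t$, and it \emph{tests}
$\gamma_t[e]$. Every group of check $r$ has $K_r$ cells and tests an entry of $L_{r-1}$. For every
cell, each entry of $L_{r-1}$ is tested by exactly one group that contains the cell.

The \emph{level} of a node is the largest $r$ for which $\hat L_{r-1}$ is wrong. True nodes have
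level $0$.

\begin{lemma}\label{lem:check}
Two nodes of level at most $r$ in different cells are joined by check $r$ if and only if their
cells lie in a common group of check $r$ and both nodes guess the tested entry wrongly.
\end{lemma}

\begin{proof}
Both nodes guess $L_r,\dots,L_{2T}$ correctly. Let $r=2t-1$. Then $\hat\gamma_t$ is correct, and so
is $\hat\alpha$, which is part of $\hat\gamma_{t'}$ for some $t'\ge t$. Hence the condition on $x$
and $x'$ says that the cells are in a common group. In that case $\hat f_e=f_e$, and by
\eqref{eq:split} a node violates the equation exactly when $\hat\delta_{t-1}$ is wrong.

Let $r=2t$. The cells of a group of check $2t$ have the same label $\gamma_t$. By
\eqref{eq:merge}, the quotient in the check equals $\gamma_t[e]$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:force}}

The definition of the graph uses no labels other than $\delta_T$. Both $|Q_T|$ and the number of
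nodes in a cell are at most $2^{(5T+d\rho)b}$, which is $N^{o(1)}$ by \eqref{eq:size}. So
$n=N^{1+o(1)}$. The neighbors of a node at position $x$ lie at positions in
$\bigcup_t(x+E_t(A))$, so its degree is $N^{o(1)}$.

Let $\IS$ be an MIS, and let $M$ be the number of cells. A node of level $r\ge1$ guesses wrongly
an entry that is tested by one of its groups of check $r$. By Lemma~\ref{lem:check} and the clique
edges, at most one node of $\IS$ of level $r$ does so in each group. Check $r$ has at most
$(\rho+4)M/K_r\le\ell M/B^r$ groups. Thus
\begin{equation}\label{eq:few}
  \IS\text{ contains at most }\ell M/B^r\text{ nodes of level }r .
\end{equation}

Next we count the true neighbors of a node $v$ of level $r\ge1$. One of them is in the cell of
$v$. By Lemma~\ref{lem:check}, no check $r'\ge r$ joins $v$ to a true node. Each check $r'<r$ joins
$v$ to at most $\ell K_{r'}$ true nodes. For even $r'$ this holds because only that many cells are
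eligible. For odd $r'$ there are fewer than $K_{r'}$ eligible copies $q'$. All true nodes of $q'$
guess the same offset $\alpha(q')$, so only one position $x'$ satisfies
$x+E_t\hat\alpha=x'+E_t\alpha(q')$. In total, $v$ has at most
\[
  1+\ell\,(B+\dots+B^{r-1})\le2\ell B^{r-1}
\]
true neighbors.

By Lemma~\ref{lem:check}, no two true nodes are adjacent. So every true node outside $\IS$ has a
neighbor in $\IS$ of positive level. By \eqref{eq:few}, the number of such true nodes is at most
\[
  \sum_{r=1}^{2T}\frac{\ell M}{B^r}\cdot2\ell B^{r-1}=\frac{4T\ell^2}{B}\,M\le\frac{4M}{\ell}.
  \tag*{\qed}
\]

\section{Evaluating $d$ steps of a probe program with one MIS}\label{sec:plant}

We now prove the main case of Theorem~\ref{thm:red}.

\begin{theorem}\label{thm:block}
Under the hypotheses of Theorem~\ref{thm:red}, any given bit of the final state of a probe program
of length $d$ can be computed in $O(R(n))$ rounds, with probability at least $3/5$.
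\end{theorem}

\subsection{Outline}

We may assume that every bit of every state after the initial one is read from the table. To
arrange this, double the table, and let the new half return the last bit of the address. We keep
the notation $N=2^{\ell}$. A shorter program can be padded to length $d$.

The \emph{seed} of the reduction consists of independent keys $\key_0,\dots,\key_T$ and a uniformly
random \emph{root} $q^*\in Q_T$. Write $i_t^*$ for the split coordinate of $q^*$ in step $t$. The
key $\key_t$, for $t\ge1$, provides the masks of step $t$. Every other random bit that is used to
construct a system has a name of $O(\ell)$ bits, and is read from $F_{\key_0}$ at that name.

\paragraph{Known functions and formulas.}
A \emph{known constant} is a value that is computed from the seed and the program. A \emph{known
function} is a function $X\to\F$ whose value at $x$ is computed from $x$, known constants, and
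table entries $\beta_\omega(x+s)$, where each $s$ is a known constant. We bound the cost of these
computations in Section~\ref{sec:finish}.

An \emph{atom of rank $j$} is a function $x\mapsto\beta_\omega(x+M_\omega z)$, where $z$ is one of
the addresses that the program probes in step $j$. A \emph{formula} is a binary tree of additions
and multiplications whose leaves are atoms and known functions. Its \emph{rank} is the largest rank
of its atoms. A formula without atoms has rank $0$ and is a known function. The reduction can write
down a formula without evaluating it, because an atom is specified by $\omega$ and the name of a
probe.

By Lemma~\ref{lem:spread}, a bit of the state after step $j\ge1$ equals a sum of $|\Omega|$ atoms
of rank $j$, \emph{at every} $x\in X$. The circuits of the program have depth at most $m$, and
$\log|\Omega|=O(m)$. Writing their gates as arithmetic operations, we obtain the following fact.
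\begin{quote}
$(\ast)$\quad Each bit of an address probed in step $j$ equals, at every $x$, a formula of rank at
most $j-1$ and depth $O(m)$.
\end{quote}

\paragraph{The planted system.}
We define systems $\Sigma_0,\dots,\Sigma_T$. In $\Sigma_0$, let
$\delta_0(x)=\mathsf{out}+\mu(x)$, where $\mathsf{out}$ is the bit we want and the values
$\mu(x)\in\F$ are random. Step $t$ puts $\Sigma_{t-1}$ into slot $i^*_t$. Hence in $\Sigma_T$,
\begin{equation}\label{eq:root}
  \delta_0(q^*,x)=\mathsf{out}+\mu(x)\qquad\text{for all }x\in X .
\end{equation}
The reduction computes only the last labels of $\Sigma_T$. We number the phases backwards, from
$j=d$ to $j=1$, and maintain the following invariant.

\paragraph{Invariant:}
At the start of phase $j$, the newest label of each copy, as a function of $x$, is given by a
formula of rank at most $j$ and depth at most $h$. After phase $1$ it is given by a formula of rank
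$0$ and depth at most $h$.

\medskip
The invariant holds initially by Lemma~\ref{lem:spread}.

\begin{algorithm}[H]
\caption{Outline of the reduction}\label{alg:red}
\begin{algorithmic}
\State Compute the tables $\beta_\omega$; choose and broadcast the seed
\For{$j=d,d-1,\dots,1$} \Comment{on formulas only, without communication}
  \State Reduce each formula to a single leaf in $h$ plain steps
  \State Remove the remaining atom of each copy in $m$ shift steps
\EndFor
\State Evaluate the last labels and build $G(\Sigma_T)$
\State Find an MIS, and take its node in the cell $(q^*,x^*)$ for a random $x^*\in X$
\State Output $\hat\delta_0+\mu(x^*)$
\end{algorithmic}
\end{algorithm}

\subsection{One planted step}\label{sec:step}

Suppose that for every copy $u$ of $\Sigma_{t-1}$ we have written
\begin{equation}\label{eq:form}
  \delta_{t-1}(u,x)=U_u(x)\,V_u(y)+Y_u(x),\qquad\text{where }y=x+E_t\alpha(u).
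\end{equation}
The next two subsections say how to choose $U_u$, $V_u$, and $Y_u$.

Put $\Sigma_{t-1}$ into slot $i^*=i_t^*$. Fill the other slots with fresh samples of $\D_{t-1}$,
which we call \emph{decoys}. The labels of a decoy are known functions, and its offsets are known
constants. In a shift step we will then change these offsets as in Lemma~\ref{lem:offset}.

For the group $(u,y)$, define five \emph{masks} $\nu_1,\dots,\nu_5\in\F$. Bit $e$ of $\nu_c$ is
$F_{\key_t}(u,y,c,e)$. Let $V=V_u(y)$, and let $U$ and $Y$ be the values of $U_u$ and $Y_u$ at the
member of the group in slot $i^*$. Choose the affine functions of the group by
\begin{equation}\label{eq:choose}
  f_1(0)=V+\nu_1,\qquad f_2(0)=\nu_2V+\nu_3,\qquad
  f_1(\lambda_{i^*})=\nu_4,\qquad f_2(\lambda_{i^*})=\nu_5 .
\end{equation}
The member in slot $i^*$ takes $a=U+\nu_2$, and the other members take random values $a$. The rest
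of the split, and the merge, follow Section~\ref{sec:systems}.

\begin{lemma}\label{lem:step}
The planted step has the following properties.
\begin{enumerate}
\item[(i)] In slot $i^*$,
$(a,g,p_1,p_2)=(U+\nu_2,\ \ Y+U\nu_1+\nu_1\nu_2+\nu_3,\ \ \nu_4,\ \ \nu_5)$.
\item[(ii)] In every other slot, each of $a,g,p_1,p_2$ has the form $U'V+Y'$, where $U'$ and $Y'$
are formulas of constant size in the masks and in known functions.
\item[(iii)] If the masks are independent and uniform, then so are $f_1$, $f_2$, and the value $a$
in slot $i^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
In slot $i^*$, equations \eqref{eq:split}, \eqref{eq:form}, and \eqref{eq:choose} give
\[
  g=UV+Y+(U+\nu_2)(V+\nu_1)+\nu_2V+\nu_3=Y+U\nu_1+\nu_1\nu_2+\nu_3 .
\]
In another slot $i$, the values $a$ and $\delta_{t-1}$ are known functions, and
$g=\delta_{t-1}+a(V+\nu_1)+\nu_2V+\nu_3$. Moreover,
$p_e=(1+\lambda_i/\lambda_{i^*})f_e(0)+(\lambda_i/\lambda_{i^*})f_e(\lambda_{i^*})$ for $e=1,2$.
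This proves (i) and (ii). For fixed $U$ and $V$, the map from $(\nu_1,\dots,\nu_5)$ to
$(f_1(0),a,f_2(0),f_1(\lambda_{i^*}),f_2(\lambda_{i^*}))$ is a bijection of $\F^5$, which proves
(iii).
\end{proof}

Thus slot $i^*$ no longer depends on $V$, and the other slots do not depend on $U$ or $Y$.

\subsection{Plain steps: reducing a formula to one leaf}

\begin{lemma}\label{lem:plain}
Suppose that the invariant holds at the start of phase $j$. We can choose the plain steps so that,
after $k\le h$ of them, the newest label of each copy is $cZ+c'$, where $c$ and $c'$ are known
functions and $Z$ is a formula of rank at most $j$ and depth at most $h-k$.
\end{lemma}

\begin{proof}
The case $k=0$ is the invariant. In a plain step $y=x$, so the masks are known functions. Given a
label $cZ+c'$, we satisfy \eqref{eq:form} by taking
\[
  (U,V,Y)=
  \begin{cases}
    (cZ_1,\ Z_2,\ c') & \text{if }Z=Z_1\cdot Z_2,\\
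    (c,\ Z_2,\ cZ_1+c') & \text{if }Z=Z_1+Z_2,\\
    (0,\ Z_2,\ cZ_1+c') & \text{if $Z$ is a leaf, where we set $Z_1=Z$ and $Z_2=0$.}
  \end{cases}
\]
By Lemma~\ref{lem:step}, the entries of $\gamma_t$ are affine in $Z_1$ in slot $i^*$, and affine in
$Z_2$ in the other slots, with known coefficients. The merge takes known linear combinations of
these entries, so the same holds for $\delta_t$.
\end{proof}

\subsection{Shift steps: removing an atom}

Let $t_0$ be the last plain step of phase $j$, and fix a copy $u\in Q_{t_0}$. We describe what the
shift steps do to the copies with prefix $u$. The quantities $\beta$, $\eta$, and $\zeta_k$ below
depend on $u$.

By Lemma~\ref{lem:plain}, the newest label of $u$ is $cZ+c'$ for a leaf $Z$. If $Z$ is an atom
$\beta_\omega(x+M_\omega z)$, let $\beta=\beta_\omega$ and $\eta=M_\omega z$. If $Z$ is known, move
$cZ$ into $c'$, set $c=0$ and $\eta=0$, and let $\beta$ be any of the tables. In both cases the
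label is
\[
  c(x)\,\beta(x+\eta)+c'(x).
\]
Write $\eta=(\eta_1,\dots,\eta_m)\in A^m$. For $0\le k\le m$, let $\eta^{>k}$ be $\eta$ with its
first $k$ blocks set to zero, and let
\[
  \zeta_k=\eta_{k+1}+\dots+\eta_m\in A .
\]
We choose the offsets as follows.
\begin{itemize}
\item At time $t_0$, copy $u$ gets the offset $\zeta_0+\theta_u$, where $\theta_u\in A$ is random.
\item In the $k$th shift step, we add $\zeta_k$ to the offset of every decoy copy with prefix $u$.
\end{itemize}
So every offset is $\zeta_{k'}+\theta$ for some $k'$ and some known constant $\theta$. The reduction
cannot evaluate these offsets, but it has formulas for everything that it needs from them.

\begin{lemma}\label{lem:masks}
There is $h_1=O(m)$, independent of $C$, such that the following holds for every copy with prefix
$u$ in a shift step of phase $j$. Each mask of the group of its cell at $x$, as a function of $x$,
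is given by a formula of rank at most $j-1$ and depth at most $h_1$. The same holds for every known
linear combination of the coordinates of its offset.
\end{lemma}

\begin{proof}
The vector $\eta$ is an $\F_2$-linear function of the $\ell$ bits of an address probed in a step
$j'\le j$, or it is zero. By $(\ast)$, these bits are formulas of rank at most $j-1$ and depth
$O(m)$. A linear combination of the coordinates of $\zeta_{k'}+\theta$ is a known constant plus a
known linear combination of these bits. Likewise, each bit of $y=x+E_t(\zeta_{k'}+\theta)$ is a
known function plus a sum of some of these bits. Substitute these sums into the formula for $F$,
with the key bits as known leaves, and combine $b\le\ell$ outputs into a field element. All of this
adds $O(\log\ell)$ to the depth.
\end{proof}

\begin{lemma}\label{lem:shift}
There is an absolute constant $c_0$ for which we can choose the shift steps so that the following
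holds after $k\le m$ of them. Each copy $v$ with prefix $u$ has offset $\zeta_{k(v)}+\theta_v$ with
$k(v)\le k$, and newest label
\[
  U_v(x)\,\beta\bigl(x+s_v+\eta^{>k}\bigr)+Y_v(x).
\]
Here $\theta_v$ and $s_v$ are known constants, $U_v$ and $Y_v$ are formulas of rank at most $j-1$
and depth at most $h_1+c_0k$, and $U_v=0$ unless $k(v)=k$.
\end{lemma}

\begin{proof}
For $k=0$ take $U_u=c$, $Y_u=c'$, and $s_u=0$. Consider the $k$th shift step $t$ and a copy $v$ of
$\Sigma_{t-1}$. If $k(v)<k-1$, then $U_v=0$, and \eqref{eq:form} holds with $V_v=0$. If
$k(v)=k-1$, then \eqref{eq:form} holds with
\[
  V_v(y)=\beta\bigl(y+E_t\alpha(v)+s_v+\eta^{>k-1}\bigr).
\]

First consider slot $i^*$. By Lemmas~\ref{lem:step}(i) and~\ref{lem:masks}, the entries
$a,g,p_1,p_2$ are formulas of rank at most $j-1$ and depth at most $h_1+c_0(k-1)+O(1)$. So is their
linear combination in \eqref{eq:merge}. The new copies therefore have the required form, with first
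factor $0$ and with the offset of $v$.

Now consider a decoy copy $(v,i)$. Its offset is $\zeta_k+\theta$ for a known constant $\theta$, so
its cell at $x$ lies in the group with $y=x+E_t(\zeta_k+\theta)$. If $k(v)=k-1$, then
\begin{align*}
  V_v(y)&=\beta\bigl(x+E_t(\zeta_k+\zeta_{k-1})+E_t(\theta+\theta_v)+s_v+\eta^{>k-1}\bigr)
        =\beta\bigl(x+s+\eta^{>k}\bigr),
\end{align*}
where $s=s_v+E_t(\theta+\theta_v)$ is a known constant. Here we used $\zeta_k+\zeta_{k-1}=\eta_k$
and $E_t\eta_k+\eta^{>k-1}=\eta^{>k}$. By Lemmas~\ref{lem:step}(ii) and~\ref{lem:masks}, the new
label is $U'V_v(y)+Y'$, where $U'$ and $Y'$ have rank at most $j-1$ and depth at most $h_1+O(1)$.
This is the required form. If $V_v=0$, we replace $U'$ by $0$.

Finally, for $k=m$ the merge also adds a known linear combination of the coordinates of the offset.
By Lemma~\ref{lem:masks} we can include it in the second summand, in every slot.
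\end{proof}

Since $\eta^{>m}=0$, the factor $\beta(x+s_v+\eta^{>m})$ is a known function. So at the end of the
phase every newest label is a formula of rank at most $j-1$ and depth at most $h_1+c_0m+2$. This is
at most $h$ if $C$ is large enough, and the invariant is restored.

\subsection{The root is hidden}

\begin{lemma}\label{lem:hide}
Fix the table and the program. No circuit of size $\poly(N)$ distinguishes, with advantage more
than $N^{-\omega(1)}$, the pair $(\Sigma_T,q^*)$ from a pair that consists of a sample of $\D_T$ and
an independent uniform element of $Q_T$.
\end{lemma}

\begin{proof}
Given the table, all the experiments below can be run in time $\poly(N)$. The key $\key_0$ is used
only through values of $F_{\key_0}$. So we may replace this function by a uniformly random one, at
a cost of $N^{-\omega(1)}$ in the advantage.

An \emph{ideal step $t$} takes a system at time $t-1$, puts it into slot $i_t^*$, fills the other
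slots with independent samples of $\D_{t-1}$, and continues as in Section~\ref{sec:systems}. In
experiment $\mathcal H_t$ we start from $\Sigma_0$, perform planted steps $1,\dots,t$ and ideal
steps $t+1,\dots,T$, and output the final system together with $q^*$. Thus $\mathcal H_T$ outputs
$(\Sigma_T,q^*)$.

In $\mathcal H_0$, the mask $\mu$ makes $\Sigma_0$ a sample of $\D_0$. By induction, for every fixed
value of $q^*$, the system at time $t$ has distribution $\D_t$. So $\mathcal H_0$ outputs the second
pair in the lemma.

It remains to compare $\mathcal H_t$ with $\mathcal H_{t-1}$. Condition on $q^*$ and on the first
$t-1$ steps. This fixes the functions in \eqref{eq:form}, and in a shift step it fixes the values
$\zeta_k$. By Lemma~\ref{lem:offset}, the decoys of step $t$ are independent samples of $\D_{t-1}$
even after their offsets are changed. If $t$ is the last plain step of a phase, the new offsets
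$\zeta_0+\theta_u$ are independent and uniform. The later steps of $\mathcal H_t$ do not use
$\theta_u$, so these offsets can be drawn directly.

The later steps of $\mathcal H_t$ do not use any formulas either. Hence $\mathcal H_t$ can be run
with oracle access to $F_{\key_t}$, which is needed only for the masks of step $t$. If this oracle
is a uniformly random function, then Lemma~\ref{lem:step}(iii) shows that step $t$ has exactly the
distribution of an ideal step, and we obtain $\mathcal H_{t-1}$. So consecutive experiments are
distinguished with advantage $N^{-\omega(1)}$. Summing over $t\le T$ proves the lemma.
\end{proof}

\subsection{Completing the proofs of Theorems~\ref{thm:block}, \ref{thm:red},
and~\ref{thm:main}}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
We implement Algorithm~\ref{alg:red}. The tables $\beta_\omega$ take $O(1)$ rounds by
Lemma~\ref{lem:spread}. The seed and the program have size $N^{o(1)}$ and are broadcast.

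Consider a cell $(q,x)$. Its machine follows the prefixes of $q$ through the $T$ steps and builds
the expression for the last label. We bound the size of this expression, including the descriptions
of its known functions. A label of a decoy is computed in time $\poly(\ell)$, by following
\eqref{eq:split} and \eqref{eq:merge} for that one cell and reading the random choices from
$F_{\key_0}$. Each step uses $O(1)$ copies of the previous expression and adds new material of size
$2^{O(m)}$. So the final expression has size $2^{O(T)}=N^{o(1)}$.

By the invariant, this expression is a known function. It reads $N^{o(1)}$ entries of the tables
$\beta_\omega$, at addresses that depend only on the seed, the program, and the cell. All machines
fetch these entries at once by Lemma~\ref{lem:comm} and compute the last labels.

Each cell then fetches the last labels of the $N^{o(1)}$ cells to which it may be adjacent, and
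lists its edges. We number the nodes in the lexicographic order of their cells and guesses, and
distribute the edges in sorted order. So the input of the MIS algorithm, including its layout,
depends only on $G(\Sigma_T)$. The algorithm runs for $R(n)$ rounds with local space
$O(n^{\eps})=O(N^{\eps'})$.

Say that the run \emph{succeeds} if the output of the MIS algorithm contains the true node of the
cell $(q^*,x^*)$ and no other node of that cell. In this case Algorithm~\ref{alg:red} outputs
$\mathsf{out}$, by \eqref{eq:root}. If the root were uniform and independent of a system drawn from
$\D_T$, then Theorem~\ref{thm:force} would give success probability at least
$\frac23(1-4/\ell)$. Since the MIS algorithm is efficient, a randomized circuit of size $\poly(N)$
can run it on $G(\Sigma_T)$ and test for success, given $(\Sigma_T,q^*)$. By
Lemma~\ref{lem:hide}, the actual success probability is at least
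$\frac23(1-4/\ell)-N^{-\omega(1)}\ge\frac35$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Cut the program into $\lceil t/d\rceil$ pieces of length at most $d$, and evaluate them in order.
For each piece, apply Theorem~\ref{thm:block} to all bits of its final state in parallel. Repeat
each application $O(\ell)$ times in parallel, with independent seeds, and take the majority. This
makes the overall error probability $1/\poly(N)$ and keeps the total space polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $R(n)=o(\log^{1/4}n/\log\log n)$, and choose $\eps'\in(\eps,1)$. Since
$n=N^{1+o(1)}$, we have $R(n)=o(d)$. Theorem~\ref{thm:red} then evaluates all probe programs of
length $\log N$ in $o(\log N)$ rounds with local space $O(N^{\eps'})$. This contradicts
Conjecture~\ref{conj:probe}.
\end{proof}

\section{Adaptive probes are sequential relative to a random oracle}\label{sec:oracle}

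We show that the analogue of Conjecture~\ref{conj:probe} holds when the state is updated by a random
function. The construction is a variant of the hash chain of Chung, Ho, and Sun \cite{CHS20}.
Reading several blocks in each step removes their polylogarithmic loss.

Let $w=\ell^2$. View the table as containing $W$ blocks of $w$ bits, where $W$ is the largest power
of two with $Ww\le N$. Fix a constant $c$. For $y\in\{0,1\}^w$, interpret the first $c\log W$ bits
of $y$ as $c$ block addresses, and let $\tau[y]$ be the list of those blocks. Let $H$ be a uniformly
random function with values in $\{0,1\}^w$, which every machine can query. Define
\[
  y_0=0^w,\qquad \pi_i=(i,\,y_i,\,\tau[y_i]),\qquad y_{i+1}=H(\pi_i).
\]
If $H$ is replaced by a circuit of depth at most $\ell^{1/4}$ and size at most $2^{\sqrt\ell}$,
then $y_\ell$ is computed by a probe program of length $\ell+1$.

\begin{proposition}\label{prop:oracle}
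Fix constants $\eps<1$, $k\ge1$, and $c>(k+1)/(1-\eps)$. Consider an algorithm with at most $N^k$
machines and local space $O(N^{\eps})$, in which each machine makes at most $N^k$ queries to $H$ per
round. If it runs for fewer than $\ell$ rounds, then it outputs $y_\ell$ with probability $o(1)$,
over uniformly random $\tau$ and $H$.
\end{proposition}

\begin{proof}
Fix the random bits of the algorithm. Choose $\tau$, a random function $H_0$, and
$y_1,\dots,y_\ell$ independently and uniformly. Let $H_r$ agree with $H_0$, except that
$H_r(\pi_i)=y_{i+1}$ for $i<r$. Then $H=H_\ell$ is a uniformly random function with chain
$y_0,\dots,y_\ell$.

Consider the modified execution that uses $H_r$ in round $r$. Its first $r$ rounds are independent
of $y_{r+1},\dots,y_\ell$. In particular, it outputs $y_\ell$ with probability $2^{-w}$. It agrees
with the real execution unless, in some round $r$, a machine queries $\pi_i$ for some $i\ge r$. For
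a fixed machine and $i>r$, this has probability at most $N^k2^{-w}$.

It remains to treat $i=r$. Fix a machine, $H_0$, and $y_1,\dots,y_{r-1}$. Let $\sigma(\tau)$ consist
of the memory of the machine at the start of round $r$ and the blocks
$\tau[y_0],\dots,\tau[y_{r-1}]$. This is a string of some fixed length $s=N^{\eps+o(1)}$, and it
does not depend on $y_r$. The queries of the machine in round $r$ are determined by $\sigma(\tau)$
and $y_r$. For any string $\sigma$, let $p(\sigma,\tau)$ be the probability, over $y$, that the
queries determined by $\sigma$ and $y$ include $(r,y,\tau[y])$.

For fixed $\sigma$, the expectation $\mathbf E_\tau[p(\sigma,\tau)^s]$ is the probability that this
happens for each of $s$ independent values of $y$. Reveal these values, and the blocks they
address, one at a time. Except with probability $(cs/W)^c$, the next value addresses a block that
has not been revealed. The queries then contain that block in the right place with probability at
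most $N^k2^{-w}$. Hence
\[
  \mathbf E_\tau\bigl[p(\sigma,\tau)^s\bigr]\le\xi^s,\qquad\text{where }
  \xi=(cs/W)^c+N^k2^{-w}\le N^{-k-1}.
\]
Summing over all $2^s$ strings $\sigma$ gives $\mathbf E_\tau[p(\sigma(\tau),\tau)^s]\le(2\xi)^s$.
By Jensen's inequality, the machine queries $\pi_r$ with probability at most $2\xi$. A union bound
over machines, rounds, and indices $i$ completes the proof.
\end{proof}

Proposition~\ref{prop:oracle} is evidence for the conjecture and not a proof of it. It cannot be
combined directly with Theorem~\ref{thm:red}, because the reduction evaluates the circuits of the
program gate by gate. It does show that a refutation of the conjecture would have to use the
structure of those circuits.

\section{Conclusions}

We have shown that one MIS computation in low-space \MPC{} can perform $\log^{1/4-o(1)}n$ adaptive
memory accesses. If shallow pseudorandom functions exist and such accesses cannot be sped up, then
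the round complexity of MIS for efficient algorithms lies between $\log^{1/4-o(1)}n$ and
$\widetilde O(\sqrt{\log n})$.

The exact exponent remains open. We lose because the group sizes grow geometrically, so that $T$
steps cost $2^{\widetilde O(T^2)}$ in the size of the graph. A cost of $2^{\widetilde O(T)}$ would
balance at $d\approx m\approx\sqrt{\log n}$ and match the algorithm of Ghaffari and Uitto. Our
graphs are not line graphs, so the result does not cover maximal matching. It would also be
interesting to remove the cryptographic assumption, or to prove a polylogarithmic bound from the
conjecture on one versus two cycles.

\end{document}
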